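# Polylogarithmic distance labels and dynamic reachability in minor-free digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Thorup showed that planar digraphs have reachability labels and $(1+\varepsilon)$-approximate distance labels of polylogarithmic size. We extend this to all $K_h$-minor-free digraphs, with near-linear construction time and polynomial dependence on $h$. The best previous oracles with polylogarithmic query time used about $n^{2-1/h}$ space, even for reachability.

We also show that labelings of subgraphs can be merged in time near-linear in the size of their common boundary. This gives dynamic reachability and $(1+\varepsilon)$-approximate distances with $n^{o(1)}$ query time. The update time is $n^{o(1)}$ in the incremental and offline fully dynamic settings, and $n^{1/2+o(1)}$ in the online fully dynamic setting. Even for reachability in planar digraphs, the best previous bounds per operation were about $n^{0.49}$ offline and $n^{0.664}$ online. As an application, we approximate dynamic time warping under translation in time $n^{2+o(1)}$.

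## 1. Introduction

A digraph is *$K_h$-minor-free* if its underlying undirected graph has no $K_h$ minor. Planar digraphs are $K_5$-minor-free.

### 1.1 Previous results

In this subsection $h$ and $\varepsilon$ are fixed and weights are polynomially bounded.

**Static oracles.** Thorup [22] gave polylogarithmic labels for reachability and $(1+\varepsilon)$-approximate distances in planar digraphs. Abraham and Gavoille [1] obtained such distance labels for *undirected* minor-free graphs.

Much less was known for minor-free *digraphs*. Separators give labels of size $\tilde O(\sqrt n)$ [14]. Le and Wulff-Nilsen [19] obtained subquadratic space with logarithmic query time for unweighted digraphs. Karczmarz and Zheng [16] gave reachability and $(1+\varepsilon)$-approximate distance oracles with $\tilde O(n^{2-1/h})$ space and preprocessing time and at most logarithmic query time. To our knowledge, it was open whether near-linear space and polylogarithmic query time are possible, even for reachability.

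**Dynamic planar digraphs.** For reachability, Subramanian [21] obtained $\tilde O(n^{2/3})$ time per operation. Diks and Sankowski [10] obtained $\tilde O(\sqrt n)$ when the embedding is fixed. Karczmarz and Włodarczyk [15] recently obtained $O(n^{0.664})$ online without a fixed embedding, and $\tilde O(n^{0.49})$ offline. They leave subpolynomial time open in both settings.

For distances, the known bounds are $\tilde O(n^{2/3})$ online [12], and $\tilde O(\sqrt n)$ for offline weight changes or online weight decreases [9]. With $(1+\varepsilon)$-approximation, subpolynomial time was known for undirected planar graphs [7, 13].

### 1.2 New results

Throughout, $G$ is a $K_h$-minor-free digraph with $h\ge3$ and $n\ge2$ vertices. It has no loops or parallel edges, and its edge weights lie in $\{1,\dots,W\}$. Let $0<\varepsilon\le1$ and
$$\lambda=\frac h\varepsilon\log(2nW).$$
Here $\log$ is binary, and $\mathrm{poly}(\lambda)$ denotes a polynomial of absolute constant degree.

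A *query* $(x,y)$ asks for a number between $d(x,y)$ and $(1+\varepsilon)d(x,y)$. The answer is $\infty$ exactly when $y$ is unreachable from $x$, so queries decide reachability exactly.

**Theorem 1 (static).** In expected time $n\,\mathrm{poly}(\lambda)$ one can assign a label of $\mathrm{poly}(\lambda)$ bits to each vertex, so that any query can be answered from the labels of its two vertices in time $\mathrm{poly}(\lambda)$.

In the dynamic theorems an update inserts or deletes an edge. The only structural promise is that the graph is $K_h$-minor-free at all times. Fix an integer $L$ with $1\le L\le\log n$.

**Theorem 2 (incremental and offline).** Suppose the deletion time of each edge, possibly $\infty$, is announced when the edge appears. After expected preprocessing time $n\lambda^{O(L)}$, updates take expected amortized time $n^{1/L}\lambda^{O(L)}$ and queries take time $\lambda^{O(L)}$.

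This covers both the online insertion-only problem and the offline fully dynamic problem.

**Theorem 3 (online fully dynamic).** After expected preprocessing time $n\lambda^{O(L)}$, arbitrary online updates take expected amortized time $n^{1/2+O(1/L)}\lambda^{O(L)}$ and queries take time $\lambda^{O(L)}$.

All answers are always correct, and the time bounds hold against an adaptive adversary.

For fixed $h,\varepsilon$ and $W=n^{O(1)}$, take $L=\Theta(\sqrt{\log n/\log\log n})$. Each factor $n^{o(1)}$ in the following table is then $2^{O(\sqrt{\log n\log\log n})}$.

| Problem | Previous bound | This paper |
|---|---|---|
| Minor-free digraphs: space for polylogarithmic queries | $\tilde O(n^{2-1/h})$ [16] | $\tilde O(n)$ |
| Offline planar reachability | $\tilde O(n^{0.49})$ [15] | $n^{o(1)}$ |
| Online planar reachability | $O(n^{0.664})$ [15] | update $n^{1/2+o(1)}$, query $n^{o(1)}$ |
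| Offline or incremental directed planar $(1+\varepsilon)$-distances | $\tilde O(\sqrt n)$, exact [9] | $n^{o(1)}$ |
| Online directed planar $(1+\varepsilon)$-distances | $\tilde O(n^{2/3})$, exact [12] | update $n^{1/2+o(1)}$, query $n^{o(1)}$ |
| $(1+\varepsilon)$-approximate dynamic time warping under translation | $\tilde O(n^{2.5})$ [5] | $n^{2+o(1)}$ |
| Discrete Fréchet distance under translation | $\tilde O(n^{14/3})$ [6] | $n^{4+o(1)}$ |

### 1.3 The idea and its sources

We start from the algorithm of Ben Avraham, Kaplan and Sharir [3] for the discrete Fréchet distance under translation. Its key observation is that *two directed paths that meet can exchange their tails*. Reachability across a grid block is therefore summarized by first and last reachable positions. Two summaries can be merged in time proportional to the block boundaries, and a tree of such merges gives a dynamic data structure.

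We prove a merging lemma of this kind for arbitrary minor-free digraphs. In a grid, planarity tells us which paths meet. We replace it with two ingredients.

- **Sampling.** Repeatedly cluster a family of paths, sample a few paths in each cluster, and remove every path that meets a sample. If this does not quickly exhaust the family, the graph has a $K_h$ minor (Section 3).
- **Bootstrapping.** The paths are too long to scan. However, first and last reachable positions on a path can be found by binary search, using the labels already built for shorter distances (Sections 4 and 5).

Recording first and last reachable positions on a directed path is also the basis of Thorup's oracle [22]. Our construction of a minor from random tree paths adapts the stochastic connectors of Bonnet, Korhonen, Le, Li and Masařík [4], which build on [17]. The clustering is standard ball carving [2, 20]. The hierarchy of time intervals used for Theorem 2 is also standard; see [8, 11].

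## 2. Walks and labelings

We use the word RAM. When we work in a subgraph, $n$ and $\lambda$ still refer to the whole graph. A $K_h$-minor-free graph has at most $n\,\mathrm{poly}(h)$ edges [18].

Walks in $G$ are directed, and $|P|$ denotes the total weight of a walk $P$. We store each walk as a persistent balanced tree over its edge sequence, with subtree sizes and weights. This supports the following operations in logarithmic time, without destroying the operands:

- concatenating two walks;
- extracting a subwalk or the $i$th vertex;
- finding the longest prefix of at most a given length.

Every walk we store has length $(nW)^{O(1)}$, so each operation costs $O(\lambda)$.

A *labeling* of a vertex set $X$ assigns to each $x\in X$ a set $\mathrm{Out}(x)$ of walks starting at $x$ and a set $\mathrm{In}(x)$ of walks ending at $x$. Both contain the trivial walk at $x$. The other endpoint of such a walk is its *hub*, which need not lie in $X$. Each set keeps only one shortest walk per hub. Define
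$$\mathrm{est}(x,y)=\min\{|P|+|Q| : P\in \mathrm{Out}(x),\ Q\in \mathrm{In}(y),\ P\text{ and }Q\text{ have the same hub}\}.$$
Since labels consist of actual walks, $\mathrm{est}(x,y)\ge d(x,y)$ always holds.

A labeling has

- *stretch $\alpha$* if $\mathrm{est}(x,y)\le\alpha\, d(x,y)$ for all $x,y\in X$;
- *size $s$* if $|\mathrm{Out}(x)|+|\mathrm{In}(x)|\le s$ for all $x$;
- *cost $s$* if both sets can be produced in time $s$, given $x$.

A labeling of small cost need not be stored explicitly. With cost $s$, we can compute $\mathrm{est}(x,y)$ and a walk of that length in time $s\,\mathrm{poly}(\lambda)$.

## 3. A sampling process

Let $H$ be an auxiliary digraph, possibly with loops and parallel arcs. We speak of *nodes* and *arcs* in $H$, and of *vertices* and *edges* in $G$. Let $N\ge2$ bound both the number of nodes and the number of arcs.

Each node $x$ has an image $\pi(x)\in V(G)$. Each arc $e=(x,y)$ has a *region* $R(e)\subseteq V(G)$ that contains $\pi(x)$ and $\pi(y)$ and is connected in the underlying graph of $G$. Regions may overlap arbitrarily, and $H$ need not be minor-free.

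In this section we ignore directions. For a path $Q$ in $H$, let $R(Q)$ be the union of the regions of its arcs and the images of its nodes. This set is connected.

Given an integer $\beta\ge1$, set
$$\tau=h\lceil\log 2N\rceil,\qquad p=\frac1{4\beta\tau},\qquad K=\lceil3\beta\ln 8N\rceil,$$
$$\rho=\lceil p^{-1}\ln(8K\tau N)\rceil,\qquad \eta=\frac1{\rho h^4},\qquad r=\lceil\eta^{-1}\ln(8K\tau N)\rceil.$$
The numbers $\tau,K,\rho,r$ are polynomial in $h$, $\beta$ and $\log N$.

A *run* starts with all arcs *live* and performs $\tau$ rounds. Each round has three steps.

1. **Cluster.** Mark all nodes unassigned. While some node is unassigned, pick one and draw a radius that equals $j\ge0$ with probability $p(1-p)^j$. Take the ball of that radius around the node, measured in hops along live arcs between unassigned nodes. This ball becomes a cluster, with a breadth-first tree rooted at its center. At the end, live arcs between different clusters are *cut*.
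2. **Sample.** In each cluster $C$, choose $r$ nodes independently and uniformly. For $z\in C$, let $Q_C(z)$ be the tree path from the root to $z$. The paths to the chosen nodes are the *sampled paths* of $C$.
3. **Kill.** In each cluster $C$, *kill* every live arc $e$ such that $R(e)$ meets $R(Q)$ for some sampled path $Q$ of $C$. Further arcs may be killed, by any rule that depends only on the current run.

Cut and killed arcs are no longer live. Hence each round's clusters refine those of the previous round.

**Lemma 4.** Perform $K$ independent runs. With probability at least $1/2$, all of the following hold.

(a) Every radius drawn is at most $\rho$.

(b) Each arc is cut in fewer than $K/\beta$ runs.

(c) No arc is live at the end of any run.

**Proof.** At most $K\tau N$ radii are drawn, and each exceeds $\rho$ with probability at most $e^{-p\rho}$. So (a) fails with probability at most $1/8$.

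For (b), fix a round and a live arc, and consider the first ball that contains one of its ends. Let $j$ be the distance from the center to the nearer end. The other end is at distance at most $j+1$, so the arc is cut only if the radius equals $j$. Given that the radius is at least $j$, this has probability $p$.

An arc is therefore cut in a given run with probability at most $p\tau=1/(4\beta)$. By the Chernoff bound, it is cut in at least $K/\beta$ runs with probability at most $(\mathrm e/4)^{K/\beta}\le1/(8N)$. So (b) fails with probability at most $1/8$.

After step 1, call a live arc $e$ in a cluster $C$ *heavy* if $R(e)$ meets $R(Q_C(z))$ for more than $\eta|C|$ nodes $z\in C$. A heavy arc survives the round with probability at most $(1-\eta)^r\le 1/(8K\tau N)$. So with probability at least $7/8$, every arc is killed in any round in which it is heavy. We show that this event implies (c).

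**Claim.** If $C_1\supseteq\dots\supseteq C_h$ are clusters in $h$ consecutive rounds of a run, then $|C_h|\le\max(1,|C_1|/2)$.

Suppose instead that $|C_h|\ge2$ and $|C_h|>|C_1|/2$. For each unordered pair of distinct indices $i,a\in\{1,\dots,h\}$, choose $z_{ia}=z_{ai}$ independently and uniformly from $C_h$. For each ordered pair, put
$$X_{ia}=R(Q_{C_i}(z_{ia})).$$

Consider $X_{ia}$ and $X_{jb}$ with $i<j$ and $\{i,a\}\ne\{j,b\}$, and condition on $z_{jb}$. When (a) holds, $X_{jb}$ is covered by the regions of at most $\rho$ tree arcs of $C_j$. (If $z_{jb}$ is the root, use any tree arc at the root; one exists because $|C_j|\ge2$.) These arcs lie in $C_i$ and survived its round, so they were not heavy in that round. Since $z_{ia}$ is independent of $z_{jb}$,
$$\Pr[X_{ia}\cap X_{jb}\neq\emptyset]\le\rho\,\frac{\eta|C_i|}{|C_h|}<\frac2{h^4}.$$
There are fewer than $h^4/2$ such pairs of sets. Hence we can fix the nodes $z_{ia}$ so that
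$$X_{ia}\cap X_{jb}=\emptyset\quad\text{whenever } i\neq j \text{ and } (a,b)\neq(j,i).\tag{1}$$

Let $o_i$ be the image of the root of $C_i$. It lies in every $X_{ia}$. As $h\ge3$, applying (1) with some $a\notin\{i,j\}$ shows that $o_i\notin X_{ji}$. On the other hand, $X_{ij}$ and $X_{ji}$ both contain $\pi(z_{ij})$.

For $i<j$, follow a path inside $X_{ij}$ from $o_i$ until it first meets $X_{ji}$. Let $X'_{ij}$ be the vertex set of this path without its last vertex. Define
$$B_i=\bigcup_{j>i}X'_{ij}\ \cup\ \bigcup_{j<i}X_{ij}.$$
Each $B_i$ is a union of connected sets containing $o_i$, so it is connected. The sets $B_i$ are pairwise disjoint, by (1) and because $X'_{ij}\cap X_{ji}=\emptyset$. For $i<j$, an edge joins $X'_{ij}\subseteq B_i$ to $X_{ji}\subseteq B_j$. Thus $G$ has a $K_h$ minor, a contradiction. This proves the claim.

By the claim, all clusters in round $\tau$ are single nodes. After step 1 of that round, every live arc is a loop at a root, and it is killed in step 3. So (a), (b) and (c) hold together with probability at least $5/8$. ∎

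Conditions (a)–(c) are easy to check, and we restart as soon as one fails. We therefore obtain runs satisfying all three after at most two attempts in expectation.

## 4. Covering concatenations of walks

The next lemma uses a crude labeling for short distances to build an accurate labeling for longer walks.

**Lemma 5.** Let $1/2\le D\le2nW$, let $1/\delta\le\mathrm{poly}(\lambda)$ be a positive integer, and put $\Delta=\delta D/10$. Suppose we are given

- a family $\mathcal A$ of $m\ge1$ walks in $G$, each of length at most $4D$;
- a labeling of $V(G)$ of cost $s$ whose estimate $\mathrm{est}_0$ satisfies $\mathrm{est}_0(x,y)\le2d(x,y)$ whenever $d(x,y)\le2\Delta$.

In expected time $ms\,\mathrm{poly}(\lambda)$ we can build an explicit labeling of the endpoints of the walks in $\mathcal A$ with two properties.

1. Its size is $\mathrm{poly}(\lambda)$, independently of $m$ and $s$.
2. If $\Pi$ is a concatenation of at most five walks of $\mathcal A$, going from $u$ to $v$, and $|\Pi|\le4D$, then $\mathrm{est}(u,v)\le|\Pi|+\delta D$.

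**Proof.** Keep only one shortest walk of $\mathcal A$ for each ordered pair of endpoints, so that $m\le n^2$.

**The auxiliary graph.** Split each walk into *pieces* as follows. Remove its longest prefix of length at most $\Delta$, then remove the next edge if there is one, and repeat. Discard trivial pieces. Every piece has length at most $\Delta$ or is a single edge. A prefix and the following edge together have length more than $\Delta$, so each walk has at most $8D/\Delta+1\le81/\delta$ pieces.

The graph $H$ has one node for each vertex that is an endpoint of a walk in $\mathcal A$, and a new node for each splitting point. The map $\pi$ sends a node to the corresponding vertex. Each piece becomes an arc $e$, whose region is the vertex set of the piece and whose length $|e|$ is the length of the piece.

A concatenation of at most five walks is now a directed walk in $H$ with at most $\beta:=405/\delta$ arcs. We apply Section 3 with this $\beta$. We have $N\le m\,\mathrm{poly}(\lambda)$, so $\log N=O(\lambda)$ and $\tau,K,\rho,r\le\mathrm{poly}(\lambda)$. It remains to implement the kill step and to define the labels.

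**Pivots.** The *pivots* of a cluster $C$ are the following walks in $G$:

- each piece of length at most $\Delta$ on a sampled path of $C$;
- the trivial walk at $\pi(x)$, for each node $x$ on a sampled path of $C$.

There are at most $r(2\rho+1)$ pivots, each of length at most $\Delta$. Their vertices cover $R(Q)$ for every sampled path $Q$, because a longer piece is a single edge and has no interior vertices.

Fix a pivot $P=(q_1,\dots,q_\ell)$ and a node $x\in C$. Call a position $i$ *good* if $\mathrm{est}_0(\pi(x),q_i)\le4\Delta$, and regard position $0$ as not good. If $\ell$ is not good, put $\mathrm{first}(x)=\infty$. Otherwise, use binary search to find a good position whose predecessor is not good, and call it $\mathrm{first}(x)$. This search does not require goodness to be monotone. We also obtain a walk of length at most $4\Delta$ from $\pi(x)$ to $q_{\mathrm{first}(x)}$.

If $d(\pi(x),q_i)\le\Delta$, then $d(\pi(x),q_j)\le2\Delta$ for all $j\ge i$, so all these positions $j$ are good. Hence
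$$d(\pi(x),q_i)\le\Delta\ \Longrightarrow\ \mathrm{first}(x)\le i.\tag{2}$$
Symmetrically, we compute $\mathrm{last}(x)\in\{-\infty,1,\dots,\ell\}$ such that
$$d(q_i,\pi(x))\le\Delta\ \Longrightarrow\ \mathrm{last}(x)\ge i.\tag{3}$$
When it is finite, it comes with a walk of length at most $4\Delta$ from $q_{\mathrm{last}(x)}$ to $\pi(x)$.

**The kill rule.** Kill a live arc $(x,y)$ of $C$ if, for some pivot of $C$,
$$\mathrm{first}(x')\le\mathrm{last}(y')\quad\text{for some }(x',y')\in\{(x,x),(x,y),(y,y)\}.\tag{4}$$
To see that this rule is valid for step 3, suppose the piece of $(x,y)$ contains a vertex $q_i$ of a pivot. If the piece has length at most $\Delta$, then (2) and (3) give $\mathrm{first}(x)\le i\le\mathrm{last}(y)$. Otherwise the piece is a single edge, so $q_i$ is $\pi(x)$ or $\pi(y)$. Then (4) holds for $(x,x)$ or $(y,y)$.

We may therefore assume that we have $K$ runs satisfying Lemma 4.

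**The labels.** Put $\theta=\Delta/\beta$ and $J=4D/\theta+\beta\le\mathrm{poly}(\lambda)$. Give each arc $e$ the *rounded length* $c(e)=\lceil|e|/\theta\rceil\ge1$.

Do the following for every run, round, cluster $C$ and pivot $P$ of $C$. Let $H_C$ consist of the nodes of $C$ and its arcs that are live just before the kill step. For $u,v\in C$ and $0\le j\le J$, define
$$A(u,j)=\min\{\mathrm{first}(x): H_C\text{ has a directed walk from $u$ to $x$ of rounded length}\le j\},$$
$$Z(v,j)=\max\{\mathrm{last}(y): H_C\text{ has a directed walk from $y$ to $v$ of rounded length}\le j\}.$$

The value $A(u,j)$ is the minimum of $\mathrm{first}(u)$ and the values $A(u',j-c(e))$ over arcs $e=(u,u')$ of $H_C$ with $c(e)\le j$. We compute these values in order of increasing $j$. With one concatenation per finite value, we also obtain a walk in $G$ from $\pi(u)$ to $q_{A(u,j)}$ of length at most $j\theta+4\Delta$. We treat $Z$ symmetrically.

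For endpoint nodes $u$ and $v$, add the following walks for every $j$ and every integer $0\le t\le\log\ell$.

- If $i=A(u,j)$ is finite and $2^t\lceil i/2^t\rceil\le\ell$, extend the stored walk along $P$ to position $2^t\lceil i/2^t\rceil$. Add the result to $\mathrm{Out}(u)$.
- If $i'=Z(v,j)$ is finite and $2^t\lfloor i'/2^t\rfloor\ge1$, prepend to the stored walk the part of $P$ from position $2^t\lfloor i'/2^t\rfloor$ to position $i'$. Add the result to $\mathrm{In}(v)$.

If $i\le i'$, these two rules use a common position. Indeed, take the largest $t$ such that $[i,i']$ contains a multiple of $2^t$. This multiple is unique, since one of any two consecutive multiples is divisible by $2^{t+1}$. It therefore equals both $2^t\lceil i/2^t\rceil$ and $2^t\lfloor i'/2^t\rfloor$.

**Size and time.** Each node lies in one cluster per round. Its label therefore receives $O(K\tau r\rho J\lambda)=\mathrm{poly}(\lambda)$ walks. Processing a pivot of $C$ takes time $s\,\mathrm{poly}(\lambda)$ per node and arc of $H_C$. The graphs $H_C$ of one round are disjoint, so the total expected time is $ms\,\mathrm{poly}(\lambda)$.

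**Correctness.** Let $\Pi$ be as in the statement. We may assume it is nontrivial. View it as a walk in $H$ with at most $\beta$ arcs. By Lemma 4(b), some run cuts none of its arcs. By Lemma 4(c), that run kills all of them.

Consider the first round of this run in which an arc of $\Pi$ is killed. Just before the kill step, all arcs of $\Pi$ are live, so $\Pi$ lies in a single graph $H_C$. By (4), for some pivot $P$ of $C$, the walk $\Pi$ has a prefix ending at a node $x'$ and a non-overlapping suffix starting at a node $y'$, with $\mathrm{first}(x')\le\mathrm{last}(y')$.

Let $j$ and $j'$ be the rounded lengths of this prefix and suffix. Then
$$(j+j')\theta\le|\Pi|+\beta\theta=|\Pi|+\Delta,$$
and in particular $j,j'\le J$. Moreover,
$$A(u,j)\le\mathrm{first}(x')\le\mathrm{last}(y')\le Z(v,j').$$
So $\mathrm{Out}(u)$ and $\mathrm{In}(v)$ share a hub on $P$ between positions $A(u,j)$ and $Z(v,j')$. This gives
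$$\mathrm{est}(u,v)\le(j\theta+4\Delta)+|P|+(j'\theta+4\Delta)\le|\Pi|+10\Delta=|\Pi|+\delta D.\qquad∎$$

## 5. Merging labelings

This is our analogue of the block merge of [3, Lemma 5.1].

**Lemma 6 (merging).** Let a $K_h$-minor-free digraph $G$ be the union of subgraphs $G_1,G_2,\dots$, called *parts*. Let $T\subseteq V(G)$ contain every vertex that lies in more than one part. Suppose that

- we are given the list of all $k$ pairs $(t,a)$ with $t\in T\cap V(G_a)$;
- the part containing a given vertex outside $T$ can be found in time $O(\lambda)$;
- each part has a labeling of cost $s$ and stretch $\alpha\ge1$ with respect to its own distances.

Let $1/\mathrm{poly}(\lambda)\le\gamma\le1$ satisfy $\alpha(1+\gamma)\le2$. Then, in expected time $(k+1)s^2\,\mathrm{poly}(\lambda)$, we can build a labeling of all of $V(G)$ with cost $s\,\mathrm{poly}(\lambda)$ and stretch $\alpha(1+\gamma)$. It refers to the labelings of the parts but does not modify them.

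**Proof.** The *base label* of a vertex $x\notin T$ is its label in its unique part. The base label of $x\in T$ contains only the trivial walk. If $T$ is empty, the base labels suffice, so assume it is not.

Let $\mathcal A_0$ consist of all walks in the label of $t$ in $G_a$, over the $k$ pairs $(t,a)$. Let $S\supseteq T$ be the set of their endpoints. Then $|\mathcal A_0|\le ks$ and $|S|\le2ks$. For $u,v\in S$, let $d_0(u,v)$ be the minimum length of a concatenation of walks of $\mathcal A_0$ from $u$ to $v$.

**Reduction to $S$.** Consider a shortest path from $x$ to $y$ in $G$. If it avoids $T$, it lies in one part, and the base labels give an estimate of at most $\alpha\,d(x,y)$.

Otherwise, split the path at its vertices in $T$. Each subpath lies in one part. Replace it by the two label walks that realize its estimate in that part. All of these walks belong to $\mathcal A_0$, except possibly the first if $x\notin T$ and the last if $y\notin T$. Hence there are $u,v\in S$, a base out-walk $P$ from $x$ to $u$, and a base in-walk $Q$ from $v$ to $y$, such that
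$$|P|+d_0(u,v)+|Q|\le\alpha\,d(x,y).\tag{5}$$

An explicit labeling $M$ of $S$ defines an implicit labeling $M^+$ of $V(G)$. The out-label of $x$ in $M^+$ contains its base out-walks. In addition, each base out-walk ending at a vertex $u\in S$ is concatenated with every walk in $\mathrm{Out}_M(u)$. In-labels are defined symmetrically. If $M$ has size $\mathrm{poly}(\lambda)$, then $M^+$ has cost $s\,\mathrm{poly}(\lambda)$.

**Induction on scales.** Put
$$I=\lceil\log 4nW\rceil,\qquad \delta=1/\lceil2I/\gamma\rceil,\qquad D_i=2^{i-1}.$$
Then $(1+\delta)^I\le \mathrm e^{\gamma/2}\le1+\gamma$. We build explicit labelings $M_0,\dots,M_I$ of $S$ such that
$$\mathrm{est}_{M_i}(u,v)\le(1+\delta)^i d_0(u,v)\quad\text{whenever } d_0(u,v)\le D_i.\tag{6}$$
By the reduction above and $\alpha\le2$, condition (6) implies that for all $x,y\in V(G)$,
$$\mathrm{est}_{M_i^+}(x,y)\le\alpha(1+\gamma)\,d(x,y)\quad\text{whenever } d(x,y)\le D_i/2.\tag{7}$$
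All finite distances are at most $nW\le D_I/2$, so $M_I^+$ will be the required labeling.

Weights are at least $1$, so the trivial labeling serves as $M_0$. Suppose $M_i$ has been built, with $i<I$, and let $D=D_i$. Let $\mathcal A$ consist of all walks of length at most $4D$ that belong to $\mathcal A_0$ or to a label of $M_i$.

Apply Lemma 5 to $\mathcal A$, using $M_i^+$ as the given labeling. Its hypothesis follows from (7), because $2\Delta=\delta D/5\le D/2$ and $\alpha(1+\gamma)\le2$. Obtain $M_{i+1}$ from $M_i$ by adding the new label walks of the vertices of $S$. New labels of vertices outside $S$ are discarded.

To prove (6) for $i+1$, it suffices to consider $D<d_0(u,v)\le2D$. Write an optimal concatenation as $\Pi_1\cdot A\cdot\Pi_2$. Here $\Pi_1$ is its longest initial sequence of walks with total length at most $D$, and $A\in\mathcal A_0$ is the next walk. Then $|\Pi_2|<D$.

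By (6), each of $\Pi_1$ and $\Pi_2$ can be replaced by two label walks of $M_i$, at a loss of a factor at most $(1+\delta)^i$. The result is a concatenation of five walks of total length at most $(1+\delta)^id_0(u,v)\le4D$. All five therefore belong to $\mathcal A$, and Lemma 5 gives
$$\mathrm{est}_{M_{i+1}}(u,v)\le(1+\delta)^id_0(u,v)+\delta D\le(1+\delta)^{i+1}d_0(u,v).$$

**Size and time.** The set $S$ is the same at every scale, and the size bound in Lemma 5 does not depend on $m$ or $s$. Label sizes thus grow only additively, and every $M_i$ has size $I\cdot\mathrm{poly}(\lambda)=\mathrm{poly}(\lambda)$. Each of the $I$ calls to Lemma 5 involves $ks\,\mathrm{poly}(\lambda)$ walks and a labeling of cost $s\,\mathrm{poly}(\lambda)$. The time bound follows. ∎

The walks produced by Lemma 5 have length $O(D)$. A merge therefore increases the maximum length of a label walk by $O(nW)$. We nest merges only $O(\log n)$ deep, which justifies the bound on walk lengths in Section 2.

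## 6. Proofs of the main theorems

### Proof of Theorem 1

Take each edge and each isolated vertex as a part. Each part has an exact labeling of constant cost. Apply Lemma 6 with $T=V(G)$, $\alpha=1$ and $\gamma=\varepsilon$. Here $k\le n\,\mathrm{poly}(h)$. Write out the label of every vertex, keeping only the hub and the length of each walk. ∎

For the dynamic theorems, set $\gamma=\varepsilon/(2L+4)$. We start from single edges and vertices and nest merges at most $L+2$ deep. Every labeling then has stretch at most $(1+\gamma)^{L+2}\le1+\varepsilon\le2$ and cost $\lambda^{O(L)}$. A merge with parameter $k$ takes expected time $(k+1)\lambda^{O(L)}$.

In particular, we can *add* a set $F$ of edges to a labeled graph in expected time $(|F|+1)\lambda^{O(L)}$. The parts are the old graph and the single edges of $F$, and $T$ is the set of endpoints of $F$.

Every merge uses fresh randomness, always gives a correct result, and meets its expected time bound on every valid input. Adaptivity of the updates therefore causes no difficulty.

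### Proof of Theorem 2

Let time $t$ mean the state after $t$ updates, and treat a reinserted edge as a new edge. Put $B=\lceil n^{1/L}\rceil$. For $0\le j\le L$, the *level-$j$ intervals* are the sets $\{aB^j,\dots,(a+1)B^j-1\}$ with $a\ge0$.

For such an interval $Y$, let $G_Y$ consist of all vertices and of the edges present throughout $Y$. It is $K_h$-minor-free. Since deletion times are announced, $G_Y$ is known when $Y$ begins, and we build its labeling at that moment.

At level $L$, build the labeling from scratch in expected time $n\,\mathrm{poly}(\lambda)$. This happens once every $B^L\ge n$ updates.

At a level $j<L$, let $Y'$ be the level-$(j+1)$ interval containing $Y$. Then $G_Y$ is $G_{Y'}$ together with a set $F$ of further edges. Each edge of $F$ has its insertion time or its deletion time in $Y'$, so $|F|\le B^{j+1}$. We keep the current edges in search trees ordered by insertion time and by deletion time. We can then list $F$ in time $B^{j+1}\mathrm{poly}(\lambda)$ and add it to the labeling of $G_{Y'}$.

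Level $j$ thus costs $B^{j+1}\lambda^{O(L)}$ once every $B^j$ updates. Summing over the levels gives amortized time $n^{1/L}\lambda^{O(L)}$. The constructions at time $0$ cost $n\lambda^{O(L)}$.

The graph of the current level-$0$ interval is the current graph. Its labeling answers queries in time $\lambda^{O(L)}$. ∎

### Proof of Theorem 3

We use the following separator theorem [4, Theorem 1]. There is $c=\mathrm{poly}(h)$ such that, in any $K_h$-minor-free graph with $\nu$ vertices, one can find in time $\nu\,\mathrm{poly}(h)$ a set of at most $c\sqrt\nu$ vertices whose removal leaves components of at most $2\nu/3$ vertices each.

Grouping the components splits the graph into two edge-disjoint subgraphs. They share only the separator, and each has at most $2\nu/3+c\sqrt\nu$ vertices.

We work in phases of $\lceil\sqrt n\rceil$ updates.

**Start of a phase.** Split the current graph recursively, stopping when $\nu\le(12c\log n)^2$. In every split the separator has at most $\nu/(12\log n)$ vertices. Each child therefore has at most $3\nu/4$ vertices, and the recursion has depth $d^*=O(\log n)$. The total number of vertices at any one depth is at most $n(1+1/(12\log n))^{d^*}=O(n)$.

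Retain only the leaves and the subgraphs whose depth is a multiple of $\max(1,\lceil d^*/L\rceil)$. This gives a tree of height at most $L$ in which each subgraph has at most $b=n^{O(1/L)}$ children.

Label each leaf from scratch. Label each other subgraph by merging its children, with $T$ the set of vertices shared by two or more children. The parameter $k$ is at most the total number of vertices of the children, so the whole construction takes expected time $n\lambda^{O(L)}$. This is $\sqrt n\,\lambda^{O(L)}$ per update of the phase.

Each set $T$ is contained in a union of fewer than $b$ separators. So each of these merges also satisfies $k\le b^2c\sqrt n$.

**Updates.** Keep the edges inserted during the phase and still present in a separate set $F$. Then $|F|\le\lceil\sqrt n\rceil$. Every other edge lies in exactly one leaf.

When an edge in a leaf is deleted, rebuild that leaf's labeling and redo the merges at its at most $L$ ancestors. The other labelings in the tree remain valid, because their walks lie in their own subgraphs. After every update, add the current set $F$ afresh to the root labeling, and use the result for queries.

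The expected time per update is $Lb^2c\sqrt n\,\lambda^{O(L)}=n^{1/2+O(1/L)}\lambda^{O(L)}$. ∎

## 7. Matching sequences under translation

Let $(p_i)$ and $(q_j)$ be sequences of at most $n$ points, and put $c_{ij}=p_i-q_j$. A *traversal* is a path from $(1,1)$ to the last index pair, with steps $(1,0)$, $(0,1)$ and $(1,1)$. These steps form a planar digraph.

For a translation $t$, the dynamic time warping distance $f(t)$ is the minimum over traversals of $\sum\|c_{ij}-t\|$, with the Euclidean norm. The discrete Fréchet distance uses the maximum in place of the sum. Geometric computations use the real RAM.

**Corollary 7.** For fixed dimension and fixed $\varepsilon>0$, a $(1+\varepsilon)$-approximation of $\min_t f(t)$ can be computed in expected time $n^2\,2^{O(\sqrt{\log n\log\log n})}$.

**Proof.** We use a simplified form of the space-filling-curve reduction of [5].

Let $t^*$ be optimal and $\mathrm{OPT}=f(t^*)$. We have $\|t^*-c_{11}\|\le\mathrm{OPT}$, and $f$ is $(2n-1)$-Lipschitz. Hence $\mathrm{OPT}\le f(c_{11})\le2n\,\mathrm{OPT}$. If $f(c_{11})=0$ we are done. Otherwise we try $O(\log n)$ values $g$, one of which satisfies $\mathrm{OPT}\le g\le2\,\mathrm{OPT}$.

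For each $g$, take the cube of side $2g$ centered at $c_{11}$. Consider, implicitly, its complete quadtree with leaves of diameter $\xi\in(\varepsilon g/(2n),\varepsilon g/n]$. Discard the index pairs for which $c_{ij}$ is farther than $g$ from the cube. For the right $g$, the cube contains $t^*$ and an optimal traversal is retained.

For each remaining pair $(i,j)$, partition the cube into the maximal quadtree cells that are leaves or have diameter at most $\varepsilon$ times their distance from $c_{ij}$. For fixed $\varepsilon$ and dimension, only $O(1)$ cells per level are subdivided. The partition therefore has $O(\log n)$ cells.

On a cell $Z$ of this partition, give $(i,j)$ the weight
$$w_{ij}=\Big\lceil\xi^{-1}\max_{t\in Z}\|c_{ij}-t\|\Big\rceil.$$
This is a positive integer of size $O(n)$. For all $t\in Z$,
$$\|c_{ij}-t\|\le\xi w_{ij}\le(1+\varepsilon)\|c_{ij}-t\|+2\xi.$$
Put this weight on the edges entering $(i,j)$, and add a source with an edge to $(1,1)$.

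In the depth-first order of the leaves, every cell is an interval. Sorting the interval starts gives an offline sequence of $O(n^2\log n)$ weight changes, each implemented by $O(1)$ edge updates. Apply Theorem 2, and query the distance from the source to the last pair after each group of simultaneous changes.

Each answer, multiplied by $\xi$, is at least $f(t)$ for every $t$ in the current leaf. For the right $g$, consider the query whose weights are those of a leaf containing $t^*$. Its answer, multiplied by $\xi$, is at most
$$(1+\varepsilon)\big((1+\varepsilon)\mathrm{OPT}+4n\xi\big)=(1+O(\varepsilon))\,\mathrm{OPT}.$$
Return the smallest scaled answer over all $g$, and rescale $\varepsilon$. ∎

As a by-product, we also improve the bound for the problem studied in [3].

**Corollary 8.** The discrete Fréchet distance under translation in the plane can be computed exactly in expected time $n^4\,2^{O(\sqrt{\log n\log\log n})}$.

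**Proof.** The reduction of [3, Sections 3, 5.3 and 6], in the offline form used in [6], takes $\tilde O(n^4)$ time and makes $O(\log n)$ calls to the following problem. Given $O(n^4)$ vertex activations and deactivations in the traversal grid, all known in advance, decide corner-to-corner reachability after each one. Each change amounts to at most six edge updates in a planar digraph, so Theorem 2 applies. ∎

This matches the $n^{4-o(1)}$ lower bound proved in [6] under the Strong Exponential Time Hypothesis.

## 8. What remains open

We have not optimized the exponent in $\mathrm{poly}(\lambda)$, which is large. For static planar digraphs, Thorup's labels are much smaller. We also do not obtain deterministic constructions with the same running times, or subpolynomial update time when deletions are unannounced.
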